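# Random walk on uniform planar maps converges to Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that simple random walk on a uniform planar map with $n$ edges, run at speed exactly $n$, converges to Liouville Brownian motion on the Brownian sphere. The convergence is quenched and uniform in the starting point. The Laplacian eigenvalues converge, effective resistances recover the conformal structure, and the mixing time is of order $n$. The proof rests on bounds for the extremal length of separating cycles and on an isocapacitary inequality.

## 1. Introduction

Riera [Ri], following Krikun [Kr] and Le Gall–Lehéricy [LGL], determined how short a separating cycle in the Brownian plane can be, and deduced sharp isoperimetric inequalities. A main use of isoperimetry is to control random walk. For that purpose the decisive quantity is the *extremal* length of the separating cycles. We control it and obtain the scaling limit of the walk.

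Let $M_n$ be uniform among rooted planar maps with $n$ edges, with loops and multiple edges allowed. The walk $X$ leaves each vertex along a uniformly chosen half-edge. Write $P_n$ for its transition matrix, $\pi_n(x)=\deg(x)/2n$ for its stationary law, and $0=\ell^n_0<\ell^n_1\le\cdots$ for the eigenvalues of $I-P_n$. Let $R_n$ denote effective resistance.

Let $(\hat{\mathbb C},D,\mu)$ be the unit-area $\sqrt{8/3}$-Liouville quantum gravity sphere. As a metric measure space it is the Brownian sphere [MS]. Liouville Brownian motion [Be, GRV] is the diffusion with generator $\frac12\mu^{-1}\Delta$. Write $\mathbf P_z$ for its law from $z$, and $0=\ell_0<\ell_1\le\cdots$ for the eigenvalues of minus its generator.

**Theorem 1.** *There are a coupling of the maps $M_n$ with the quantum sphere and functions $\phi_n:V(M_n)\to\hat{\mathbb C}$ such that*
$$\max_{x,y}\big|n^{-1/4}d_{M_n}(x,y)-D(\phi_nx,\phi_ny)\big|\to0,\qquad(\phi_n)_*\pi_n\to\mu\tag{1}$$
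*in probability, and the following also hold in probability.*

*(i) Let $\mathbf P^n_x$ be the quenched law of $(\phi_n(X_{\lfloor nt\rfloor}))_{t\ge0}$ when $X_0=x$. Then, for the Prokhorov distance on Skorokhod space,*
$$\max_x d_{\rm Pr}(\mathbf P^n_x,\mathbf P_{\phi_n(x)})\to0 .$$

*(ii) For every $k$, $n\ell_k^n\to\ell_k$.*

*(iii) For each $\varepsilon>0$, uniformly over vertices $x_1,\dots,x_4$ whose images $z_i=\phi_n(x_i)$ are $\varepsilon$-separated on the sphere,*
$$R_n(x_1,x_4)+R_n(x_2,x_3)-R_n(x_1,x_3)-R_n(x_2,x_4)-\frac1\pi\log\frac{|z_1-z_4||z_2-z_3|}{|z_1-z_3||z_2-z_4|}\to0 .$$

**Theorem 2.**

*(i) In the uniform infinite planar map, the extremal length of the cycles separating the hull boundaries of radii $r$ and $2r$ (see §2.2) is tight in $r\ge3$.*

*(ii) There is a tight sequence $K_n$ such that all disjoint connected sets $A,B\subset V(M_n)$ satisfy*
$$R_n(A,B)\le K_n\min(\pi_n(A),\pi_n(B))^{-5/6}.$$

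*(iii) The uniform mixing time of lazy random walk on $M_n$, divided by $n$, is tight in $(0,\infty)$. For uniform quadrangulations with $n$ faces it is $O(n)$ in probability.*

### Previous results

Statement (1) is known [LG2, Mi2, Le1, MS]. To my knowledge, parts (i)–(iii) of both theorems are new.

For walks on uniform models, the known results include:

- recurrence [GN] and subdiffusivity [BeC];
- polylogarithmic resistance bounds and the displacement exponent on the uniform infinite triangulation [GM2, GH];
- a mixing bound $n^{3/2+o(1)}$ for quadrangulations, obtained from isoperimetry [Le2].

Uniform triangulations converge to the quantum surface under the Cardy embedding [HS]. The manuscript [O1] treats Riemann uniformization of FK maps for $0<q<4$, which includes uniform maps. Neither result concerns the walk.

Invariance principles are known for discretizations of the continuum surface [GMS, BG] and for tree-weighted maps [Ho]. The manuscripts [O2, O3] give Liouville Brownian motion for the *stationary* walk on FK–Ising and tree-weighted maps, and spectral convergence in the FK–Ising case. Those models have $\gamma=\sqrt3$ and $\gamma=\sqrt2$. Theorem 1 treats pure gravity, from every starting point. It uses self-duality, so it does not give an invariance principle on quadrangulations.

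### Method

Section 3 shows that every point is surrounded, at a positive proportion of Euclidean scales, by annuli of at most typical extremal length. We do not yet know that the typical value is bounded. Section 4 shows that an infinitesimal square cannot have limiting conductance below one. Section 5 combines these facts to bound the typical value and identify the limiting energy. Sections 6 and 7 exclude traps and conclude.

The plan of combining a germ zero–one law with Dykhne's self-duality argument [Dy] also underlies [O2]. We use no result from [O1–O3]. Our covering argument follows the ideas of [HK, BC], the blow-up method comes from [FM], and Section 4 localizes the reconstruction of the Brownian snake in [AJKM].

## 2. Preliminaries

### 2.1. Networks

Let $Q_n$ be a uniform rooted quadrangulation with $n$ faces. Colour its vertices properly in black and white, with the root vertex black. For a colour $\mathsf c$, the diagonals joining vertices of colour $\mathsf c$ form a map $M_n^{\mathsf c}$. The two maps $M_n^{\mathsf c}$ and $M_n^{\bar{\mathsf c}}$ are dual and uniform. We take $M_n$ to be the black one.

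Put $\mathcal E(u)=\sum_e|du(e)|^2$, and let $\mathcal E(u;A)$ be the sum over edges in $A$. The *modulus* of a path family is the infimum of $\sum_e\rho(e)^2$ over weights $\rho\ge0$ giving each path length at least one.

For an open annulus $A$, let $\mathrm{EL}^{\mathsf c}(A)$ be the reciprocal of the modulus of the simple $\mathsf c$-cycles in $A$ that separate its two sides. Put $\mathrm{EL}=\max_{\mathsf c}\mathrm{EL}^{\mathsf c}$. For any function $u$ on the $\mathsf c$-vertices, one of these cycles $\sigma$ satisfies
$$\sum_{e\in\sigma}|du(e)|\le\big(\mathrm{EL}(A)\,\mathcal E(u;A)\big)^{1/2}.\tag{2}$$

**Lemma 2.1.** *Let finitely many simple $\mathsf c$-cycles bound open Jordan domains $O_i$, no two of which cover the sphere. Suppose the $O_i$ cover a connected set $\gamma$ and each meets $\gamma$. Then the boundaries of the maximal $O_i$ form a connected graph. It meets every connected subgraph that meets $\gamma$ and is contained in no $O_i$.*

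*Proof.* Jordan domains with disjoint boundaries are disjoint, are nested, or cover the sphere. So two maximal domains that intersect have intersecting boundaries. Both assertions follow by connectedness. ∎

### 2.2. Hulls

In the uniform infinite planar quadrangulation (UIPQ), the ball of radius $r$ is the union of the faces incident to a vertex at distance less than $r$ from the root. The hull $B_r^\bullet$ is the ball with its finite holes filled. The black diagonals form the uniform infinite planar map. We use four known facts.

**(H1)** [LGL] There are disjoint nested simple cycles $\mathcal C_r$ of diagonals surrounding the root, with all vertices of $\mathcal C_r$ at distance $r$ from it. The hull $B_r^\bullet$ determines $\mathcal C_r$ and contains every face meeting its inside. The boundary of $B_r^\bullet$ is simple, with half-length at most $H_r:=|\mathcal C_r|$.

**(H2)** [Kr, LGL] Given the part of the map inside $\mathcal C_u$, the law of the part between $\mathcal C_u$ and $\mathcal C_w$ depends only on $H_u$. With $H_0=1$,
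$$\mathbb P(H_w=q\mid H_u=p)=\frac{\varkappa(q)}{\varkappa(p)}\mathsf P_q(Y_{w-u}=p),\qquad\varkappa(p)\asymp p^{-1/2}.$$
Here $Y$ is a branching process started from $q$ individuals, with
$$\psi_m(y):=\mathsf E_1y^{Y_m}=1-\frac8{\big(\sqrt{(9-y)/(1-y)}+2m\big)^2-1}.$$
In particular $\mathbb P(H_r=q)\asymp\sqrt q\,r^{-3}\psi_r(0)^q$, and $e^{-2/r^2}\le\psi_r(0)\le e^{-1/(3r^2)}$.

**(H3)** [Le2] For $a<3/2$, the number of faces of the hull satisfies $\mathbb P(|B_r^\bullet|>tr^4)\le C_at^{-a}$, uniformly in $r$.

**(H4)** [BoG] The number of rooted quadrangulations with $N$ inner faces and a simple boundary of length $2p$ is
$$3^{N-p}\frac{(3p)!}{p!(2p-1)!}\,\frac{(2N+p-1)!}{(N-p+1)!(N+2p)!}.$$

Let $\mathcal A_r$ be the open annulus between $\mathcal C_r$ and $\mathcal C_{2r}$. For $r\ge3$ it contains $\mathcal C_{r+1}$ and $\mathcal C_{r+2}$, so $\mathrm{EL}(\mathcal A_r)<\infty$. Theorem 2(i) asserts that these variables are tight.

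In $Q_n$, say that the hull of radius $r$ at an oriented edge *exists* if the complement of the ball has a component with more than $n/2$ faces. The hull is then the complement of that component.

Filling the boundary of a possible hull $\mathfrak b$ in any way leaves the ball unchanged. The last fraction in (H4) equals $\binom{2N+p+1}{N+2p}/((2N+p)(2N+p+1))$. Hence the usual binomial estimates give
$$\mathbb P(\text{the hull at the root of }Q_n\text{ is }\mathfrak b)\le C\,\mathbb P(B_r^\bullet=\mathfrak b).\tag{3}$$
The reverse inequality, with constant $1/C$, holds when $|\mathfrak b|<n/2$ and the half-perimeter is at most $\sqrt n$.

### 2.3. The Brownian sphere and the quantum sphere

Encode $Q_n$, with a uniform marked vertex, by Schaeffer's bijection. Thus we take a uniform plane tree with $n$ edges and label increments in $\{-1,0,1\}$, and join each corner to the next corner in cyclic order with a smaller label. Corners of minimal label are joined to the marked vertex. Let $v_n(t)$ be the vertex at corner $\lfloor2nt\rfloor$, and $e_n(t)$ the oriented edge drawn from that corner.

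**(B1)** [LG2, Mi2, LGM] The contour and label functions, rescaled by $(2n)^{-1/2}$ and $n^{-1/4}$, converge to the Brownian snake $W=(\mathbf e,Z)$. Jointly, $n^{-1/4}d_{Q_n}(v_n(s),v_n(t))$ converges uniformly to a pseudometric $D_W$ determined by $W$. Moreover,
$$d_{Q_n}(v_n(s),v_n(t))\le\Xi_n\big(n^{1/4}|s-t|^{0.249}+1\big)$$
with $\Xi_n$ tight. By rerooting, the law of $(Q_n,e_n(t))$ is at most twice the uniform law. Finally, $\max|d_{M_n}-d_{Q_n}|=o(n^{1/4})$ in probability [Le1].

Let $h$ be the field of the quantum sphere, with three $\mu$-typical points sent to $0,1,\infty$.

**(Q1)** [MS, GM1] With a suitable normalization of $D$, one can couple $W$ and $h$ with a continuous surjection $\eta:[0,1]\to\hat{\mathbb C}$ such that $D(\eta(s),\eta(t))=D_W(s,t)$ and $\eta_*\mathrm{Leb}=\mu$. The metric $D$ induces the usual topology. On an open set, the field determines the measure and the internal metric, equivariantly under Euclidean isometries.

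**(Q2)** [DKRV, AHS] On a disc with closure in $\mathbb C\setminus\{0,1\}$, the law of $h$ is absolutely continuous with respect to that of a Gaussian free field (GFF) on a larger disc. (The unit-area normalization adds a constant that has a density given the unnormalized field on the disc.) The germ $\sigma$-field of the GFF at a fixed point is trivial [DMS].

**(Q3)** [DFGPS] Consider the metric of the whole-plane GFF. It is locally Hölder with respect to the Euclidean metric, with a deterministic exponent. The distances across and around a fixed round annulus have finite moments of all real orders. Ratios of such distances depend only on the field modulo constants, and their laws are invariant under similarities.

**(Q4)** [GPS, Theorem 1.2, together with (Q2)] Fix $z\in\mathbb C\setminus\{0,1\}$. Almost surely, each small neighbourhood $U$ of $z$ contains a neighbourhood $V$ of $z$ and a point $w\notin V$ such that every geodesic from $V$ to $U^c$ passes through $w$.

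**(Q5)** [GRV] Liouville Brownian motion is a Feller diffusion. The measure $\mu$ has full support and satisfies $\mu(B(z,s))\le Cs^a$ for some $a>0$. (The marked points are not exceptional, since they can be resampled.) For $f\in C(\hat{\mathbb C})$, let $Gf$ be the continuous solution of $-\Delta u=(f-\mu f)\mu$ with $\mu u=0$. The generator has domain $\{Gf+\text{const}\}$ and maps $Gf$ to $-\frac12(f-\mu f)$. The operator $G$ is compact on $L^2(\mu)$, with continuous eigenfunctions.

Let $s_*$ be the time at which $Z$ is minimal, and put $x_*=\eta(s_*)$. The curve $\eta$ factors through the tree coded by $\mathbf e$. The *skeleton* of this tree is its set of non-leaves.

**(B2)** [LG1] We have $D(x_*,\eta(t))=Z_t-\min Z$. The skeleton is mapped homeomorphically onto the set $\mathrm{Cut}$ of points with several geodesics to $x_*$. This set is disjoint from the set $\mathrm{Geo}$ of interior points of geodesics to $x_*$. Both sets are $\mu$-null. Every point outside $\mathrm{Cut}\cup\mathrm{Geo}\cup\{\eta(0)\}$ has a single preimage time, which corresponds to a leaf.

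**(B3)** [AJKM] The tree length of an arc of the skeleton is determined by the label increments along the unparametrized arc. The cyclic contour order of the three branches at a branch point is either counterclockwise at every branch point or clockwise at every branch point.

### 2.4. Extractions

An *extraction* is a subsequence of the integers, together with a Skorokhod coupling in which the convergence to $(W,D_W)$ holds almost surely. We also require almost sure convergence of countably many tight variables, specified in §3.2, §4.1 and §7.2. We then sample $(h,\eta)$ given $W$, independently of everything else. Every subsequence contains an extraction.

**Lemma 2.2.** *If the convergence to $(W,D_W)$ holds almost surely, the maps $Q_n$ can be drawn on $\hat{\mathbb C}$ so that $v_n\to\eta$ uniformly and the maximal face diameter tends to zero.*

*Proof.* Fill the faces of $Q_n$ to get a geodesic sphere in which the graph embeds isometrically and the faces have bounded diameter [Mi1]. After rescaling, realize the convergence to $(\hat{\mathbb C},D)$ inside one compact metric space.

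Take a 3-connected cubic graph $\Gamma\subset\hat{\mathbb C}$ with small faces. Each edge of $\Gamma$ is a uniform limit of paths in $Q_n$. Erase loops from these paths and keep a connecting tripod near each vertex. This gives a nearby homeomorphic copy $\Gamma_n$ of $\Gamma$ in $Q_n$. By Whitney's theorem, its faces $F_n$ correspond to the faces $F$ of $\Gamma$.

Each $F_n$ stays near $F$. Indeed, the complement of a small round disc around $F$ is connected. Points of $Q_n$ near this complement can therefore be joined to a distant vertex of $\Gamma_n$ while avoiding $\partial F_n$.

Extend the homeomorphism $\Gamma_n\to\Gamma$ over the faces by the Schoenflies theorem. Finally, let the mesh of $\Gamma$ tend to zero slowly. ∎

In an extraction we always use these drawings. Since edges of $Q_n$ correspond to corners of the tree, both $\pi_n$ and the normalized counting measure on faces converge to $\mu$.

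## 3. Separating cycles at many scales

### 3.1. Decoupling

**Lemma 3.1.** *There are an integer $L\ge4$ and constants $C,a>0$ with the following property. If $r_{i+1}\ge Lr_i$ and the event $E_i$ depends only on the annulus $\mathcal A_{r_i}$ of the UIPQ, then*
$$\mathbb P\Big(\bigcap_iE_i\Big)\le\prod_iC\,\mathbb P(E_i)^a.$$

*Proof.* Sum the transition probabilities in (H2) from perimeter $j$, keeping only the event that exactly one family survives:
$$1\ge\frac{\mathsf P_1(Y_m=j)}{\varkappa(j)}\sum_qq\varkappa(q)\psi_m(0)^{q-1}.$$
Thus $\mathsf P_1(Y_m=j)\le Cm^{-3}j^{-1/2}$. By exchangeability of the families,
$$\mathsf P_q(Y_m=p)=\frac qp\sum_{j=1}^pj\,\mathsf P_1(Y_m=j)\,\mathsf P_{q-1}(Y_m=p-j)\le\frac{Cq}{m^3\sqrt p}\,\mathsf P_{q-1}(Y_m\le p).$$
Markov's inequality, using $\psi_m(e^{-1/m^2})\le1-1/(5m^2)$, bounds the last probability by $Ce^{(p-q/5)/m^2}$. Hence for $w\ge2u$,
$$\mathbb P(H_w=q\mid H_u=p)\le Ce^{4p/w^2}\beta_w(q)\,\mathbb P(H_w=q),\qquad\beta_w(q):=e^{-q/(5w^2)}\psi_w(0)^{-q}\ge1 .$$
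The Markov property now gives
$$\mathbb P\Big(\bigcap_iE_i\Big)\le\prod_iC\,\mathbb E\Big[1_{E_i}\,\beta_{r_i}(H_{r_i})\,e^{4H_{2r_i}/(Lr_i)^2}\Big].$$
By (H2), $\beta_r(H_r)$ has a uniformly bounded moment of order $21/20$, and $H_{2r}/r^2$ has a uniformly bounded small exponential moment. For large $L$, Hölder's inequality finishes the proof. ∎

### 3.2. Good scales in the finite map

Fix any $\varepsilon_0>0$ so small that $2(C\varepsilon_0^a)^{1/2}\le L^{-500}$. For $r\ge3$, let $\Lambda(r)$ be the least number satisfying
$$\mathbb P\big(\mathrm{EL}(\mathcal A_r)>\Lambda(r)\big)\le\varepsilon_0 .$$

Put $r_{n,j}=\lfloor L^{-j}n^{1/4}\rfloor$. Call $(t,j)$ *good* if, at $e_n(t)$, the hull of radius $2r_{n,j}$ exists and $\mathrm{EL}(\mathcal A_{r_{n,j}})\le\Lambda(r_{n,j})$. Let $T_N$ consist of $\lceil L^{4.1N}\rceil$ equally spaced times in $[0,1)$.

**Lemma 3.2.** *There is a tight sequence $N_0(n)$ such that the following hold whenever $N\ge N_0(n)$ and $\delta:=L^{-N}\ge n^{-0.241}$.*

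*(a) Every vertex is within distance $\delta^{1.02}n^{1/4}$ of some $v_n(t)$ with $t\in T_N$.*

*(b) For each $t\in T_N$, the hull of radius $2r_{n,N}$ at $e_n(t)$ exists and has fewer than $\delta^{5/4}n$ faces.*

*(c) For each $t\in T_N$, the pair $(t,j)$ is good for at least half of the integers $j\in[N,1.01N]$.*

*Proof.* Part (a) follows from (B1), since $4.1\times0.249>1.02$.

By Lemma 2.2, small graph balls lie in small round discs. The complement of such a disc is connected and carries most of the faces. So all the hulls in question exist once $N$ exceeds a tight threshold.

By (3) and (H3), the volume bound fails at a given $t$ with probability at most $C\delta^{2.75\times1.495}\le C\delta^{4.11}$.

Let $k\ge N/100$ be the number of scales in (c). By (3) and Lemma 3.1, the probability that the hull exists and (c) fails at a given $t$ is at most $C'2^k(C\varepsilon_0^a)^{k/2}\le C'\delta^5$.

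Both bounds are summable over $t\in T_N$ and over $N$, uniformly in $n$. ∎

In an extraction we require $N_0(n)$ and each indicator $1\{(t,j)\text{ is good}\}$ to be eventually constant.

### 3.3. From metric scales to Euclidean scales

Write $A(z;s,s')=\{w:s<|w-z|<s'\}$. Let $\underline r_z(s)=D(z,\partial B(z,s))$. Let $\overline r_z(s)$ be the infimum of the radii of $D$-balls centred at $z$ that contain a loop surrounding $\overline B(z,s)$. Then $\underline r_z\le\overline r_z$. Put
$$y_k(z)=\log\frac{\overline r_z(2^{-k})}{\underline r_z(2^{-k-1})}\ge0 .$$

**Lemma 3.3.** *For each $\varepsilon>0$ there is $M\ge3$ such that, almost surely, for all $z\in\mathbb C\setminus\{0,1\}$,*
$$\limsup_{N\to\infty}\frac1N\sum_{k\le N}y_k(z)1\{y_k(z)>M\}\le\varepsilon .$$

*Proof.* The statement is local, so by (Q2) we may take $h$ to be a whole-plane GFF.

Let $s=2^{-k}$. Let $d_1$ be the distance across $A(x;s/4,s/3)$. Let $d_2$ be the sum of the distance across $A(x;s/4,3s)$ and the distances around $A(x;s/4,s/3)$ and $A(x;2s,3s)$. If $|z-x|\le s/100$, then
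$$\underline r_z(s/2)\ge d_1,\qquad\overline r_z(s)\le\underline r_z(s/2)+d_2 .$$
Hence $y_k(z)\le\Upsilon_k(x):=\log(1+d_2/d_1)$. By (Q3), the variables $\Upsilon_k(x)$ have a common law with all exponential moments. Each depends only on $h$ modulo constants on $A_k=A(x;s/8,4s)$.

Let $f_k$ be mean-zero test functions supported in $A_k$. Sobolev extension from $A_k$ gives, for smooth $\varphi$,
$$\Big|\int\varphi f_k\Big|\le C\,\mathrm{Var}(h,f_k)^{1/2}\,\|\nabla\varphi\|_{L^2(A_k)}.$$
The annuli $A_k$ have bounded overlap. So $\mathrm{Var}\sum_k(h,f_k)\le p\sum_k\mathrm{Var}(h,f_k)$ for a universal $p$.

Under this covariance condition, the Gaussian Hölder inequality [CDP, Theorem 1(i)] states that $\mathbb E\prod_k\Psi_k\le\prod_k\|\Psi_k\|_p$ for nonnegative functions $\Psi_k$ of the respective blocks. It extends to infinite-dimensional blocks by martingale approximation. Therefore
$$\mathbb P\Big(\sum_{k\le N}\Upsilon_k1_{\Upsilon_k>M}>\varepsilon N\Big)\le e^{-t\varepsilon N}\big(\mathbb E\,e^{pt\Upsilon_11_{\Upsilon_1>M}}\big)^{N/p}\le8^{-N},$$
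if we choose $t$ large and then $M$ large. Take a union bound over a grid of mesh $2^{-N}/100$ in a compact set, and apply Borel–Cantelli. ∎

A *normalization* of an extraction is a deterministic sequence $\lambda_n\ge1$, with a limit $\lambda_\infty\in[1,\infty]$, such that for some $c_0>0$,
$$\Lambda(r)\le\lambda_n\qquad\text{for }3\le r\le c_0n^{1/4}.$$

**Proposition 3.4.** *There are $m\in\mathbb N$ and $\alpha>0$ such that the following hold almost surely in a normalized extraction.*

*(a) For every $z\in\hat{\mathbb C}$ and every disc $U$ centred at $z$, there is a smaller concentric closed disc $V$ with $\mathrm{EL}(U\setminus V)\le\lambda_n$ for large $n$.*

*(b) For every $z\in\mathbb C\setminus\{0,1\}$, the set of $k$ such that $\mathrm{EL}(A(z;2^{-k-m},2^{-k+m}))\le\lambda_n$ for large $n$ has lower density at least $\alpha$.*

*Proof.* For each large $N$, choose $t\in T_N$ with $D(z,\eta(t))\le L^{-1.02N}$. Retain those $j\in[N,1.01N]$ for which $(t,j)$ is eventually good. The retained integers have lower density at least $1/202$.

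Let $j$ be large and retained, and put $r=L^{-j}$. We claim that, for small $s'$,
$$\overline r_z(s)<r/4\ \text{ and }\ \underline r_z(s')>4r\quad\Longrightarrow\quad\mathrm{EL}(A(z;s,s'))\le\lambda_n\text{ for large }n.\tag{4}$$
The outer boundary of the good annulus lies within $D$-distance $3r$ of $z$, hence in $B(z,s')$. Its inside meets fewer than half of the faces, so also lies in $B(z,s')$. The inside of the inner boundary contains the $D$-ball of radius $r/4$ about $z$. It therefore contains a loop surrounding $\overline B(z,s)$, and hence contains $\overline B(z,s)$. This proves (4), and (a) follows. At $z=\infty$, use the coordinate $1/z$.

For (b), put $F_k=-\log\underline r_z(2^{-k})$. Then $0\le F_{k+1}-F_k\le y_k$. By (Q3), $F_k\ge\chi k$ for large $k$, with $\chi>0$ deterministic.

Consider the large numbers $u=j\log L\le\chi N$ with $j$ retained. They are $1$-separated, and there are at least $\beta N$ of them for large $N$, with $\beta>0$ deterministic. Define $k=k(u)\le N$ by $F_k\le u<F_{k+1}$. Take $\varepsilon$ and $M$ as in Lemma 3.3, and discard $u$ in three cases.

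1. We have $y_k>M$. Each such $k$ accounts for at most $y_k+1\le2y_k$ values of $u$.
2. We have $y_{k+m}>M$ and $F_{k+m}\le u+2+y_{k+m}$. Each such $k$ accounts for at most $2y_{k+m}$ values.
3. At least $m$ of the numbers $F_i$, $i\le N+m$, lie within $M+2$ of $u$. By double counting, this affects at most $(2M+5)(N+m+1)/m$ values.

Choose $\varepsilon$ small and then $m$ large. At least $\beta N/2$ values remain, and each $k$ comes from at most $M+1$ of them.

A remaining value satisfies $F_{k+m}>u+2+y_{k+m}$ and $F_{k-m}<u-2$. Thus $\overline r_z(2^{-k-m})<e^{-u-2}$ and $\underline r_z(2^{-k+m})>e^{-u+2}$, and (4) applies. ∎

## 4. Small squares have conductance at least one

Let $S(z,s,\theta)=z+se^{i\theta}(-1,1)^2$. Its two *$\varepsilon$-ends* are the parts where $\pm\mathrm{Re}(e^{-i\theta}(\cdot-z))>(1-\varepsilon)s$. Let $\mathrm{Mod}_n^{\mathsf c}(z,s,\theta,\varepsilon)$ be the modulus of the $\mathsf c$-paths with all vertices in the square that join its two $\varepsilon$-ends. It increases with $\varepsilon\in(0,1)$.

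Call $z$ *$(\mathsf c,\theta)$-weak* if, for some $\varepsilon$,
$$\limsup_{s\to0}\ \liminf_n\ \mathrm{Mod}^{\mathsf c}_n(z,s,\theta,\varepsilon)<1 .$$

**Proposition 4.1.** *In any extraction, for each $\mathsf c$ and $\theta$, the set of $(\mathsf c,\theta)$-weak points almost surely has Lebesgue measure zero.*

We first record a duality inequality. For fixed $z,s,\theta,\varepsilon$ and large $n$,
$$\mathrm{Mod}_n^{\mathsf c}(z,s,\theta,\varepsilon)\cdot\mathrm{Mod}_n^{\bar{\mathsf c}}(z,s,\theta+\tfrac\pi2,\varepsilon)\ge1.\tag{5}$$
To prove it, let $\rho$ and $\rho^*$ be admissible for the two families. Let $w$ be the $\rho$-distance from one end, measured within the square. For $t\in(0,1)$, the edges joining $\{w\le t\}$ to $\{w>t\}$ block the first family. By planar duality in the concentric square of half-side $(1-\varepsilon/2)s$, their duals contain a path of the second family. Integrating in $t$ gives $1\le\sum\rho\rho^*\le\|\rho\|_2\|\rho^*\|_2$.

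### 4.1. Electrical data of subtrees

Let $I(t,y)$ be the component of $\{\mathbf e>y\}$ containing $t$, which may be empty. For such an interval $I$, let $\omega_I$ be the restriction of $W$ to $I$, shifted in time and space to start at zero. Let $\eta_I$ be $\eta|_{\overline I}$, reparametrized affinely by $[0,1]$.

Take independent samples $(t_i,y_i)$ with law $dt\otimes e^{-y}dy$, and put $I_i=I(t_i,y_i)$. In the discrete tree, the contour excursion above level $\lfloor y_i\sqrt{2n}\rfloor$ straddling time $2nt_i$ codes a planted subtree $\tau_{i,n}$. Shift its labels so that its root has label zero, and keep its colours.

Each face in Schaeffer's construction is obtained from one tree edge by following at most two arcs from the adjacent corners. Call a face *internal* to a subtree $\tau$ if this procedure stays among the non-root vertices of $\tau$ and never wraps around the contour. The internal faces are determined by $\tau$ alone. If $\tau$ contains no vertex of globally minimal label, no arc between two of its non-root vertices wraps around. In that case every face whose vertices are all non-root vertices of $\tau$ is internal.

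Let $J_-,J_+,J$ be finite unions of open rational subintervals of $[0,1]$, viewed as sets of normalized contour times of $\tau$. Consider the $\mathsf c$-paths that use only internal faces and vertices visited in $J$, and that join a vertex visited in $J_-$ to one visited in $J_+$. Let
$$\mathbf m(\tau)\in[0,\infty]^{\mathbb N}$$
list the moduli of these families over all $(\mathsf c,J_-,J_+,J)$. In an extraction we require the samples to converge and $\mathbf m(\tau_{i,n})\to\mathbf m_i$ for every $i$. Let $\mathcal G$ be generated by $W,h,\eta$ and the samples.

**Lemma 4.2.** *There is a probability kernel $\kappa(\omega,d\mathbf m)$, invariant under exchanging colours, with the following property. On the event that $I_i$ and $I_j$ are nonempty and disjoint, the law of $(\mathbf m_i,\mathbf m_j)$ given $\mathcal G$ is $\kappa(\omega_{I_i},\cdot)\otimes\kappa(\omega_{I_j},\cdot)$.*

*Proof.* Take $i=1$ and $j=2$. Deleting the two subtrees leaves a labelled tree $T$ with two marked corners, which are distinct outside an event of vanishing probability. Every such triple $(\tau_1,\tau_2,T)$ with $n$ edges in total comes from exactly one tree. If $\tau_i$ has $k_i$ edges and the marks have heights $a_i\sqrt{2n}$, the triple has probability
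$$\frac{1+o(1)}{3^n\mathrm{Cat}_n}\cdot\frac{k_1k_2}{n^2}\cdot\frac{e^{-a_1-a_2}}{2n}.\tag{6}$$
Given $(\tau_1,\tau_2)$, the marked tree $T$ is thus uniform, biased by $e^{-a_1-a_2}$. By (B1), its rescaled snake and marks converge to a law that depends only on $\lim(k_1+k_2)/n$.

The colours of the two marked vertices are asymptotically independent fair coins, independent of this limit. To see this, resample the label increments on the last $\lceil\log n\rceil$ ancestral edges of each mark. With probability tending to one these edge sets are disjoint. The resampling equidistributes both parities and changes the rescaled snake by $o(1)$.

Give mass $\sqrt n\,12^{-k}$ to each coloured planted labelled tree with $k\le n$ edges. Let $\mathfrak n_n$ be the image of this measure under $\tau\mapsto(\text{rescaled snake},\mathbf m(\tau))$. On trees with at least $\varepsilon n$ edges, these measures are bounded and tight. Let $\mathfrak n$ be a subsequential limit, and disintegrate it as $\mathfrak n(d\omega)\kappa(\omega,d\mathbf m)$. The kernel is colour-symmetric.

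Sum (6) over $T$ and use Stirling's formula. In the limit, the law of $(\omega_{I_1},\mathbf m_1,\omega_{I_2},\mathbf m_2)$ has a density with respect to $\mathfrak n\otimes\mathfrak n$ that depends only on $(|I_1|,|I_2|)$. Given these two lengths, the limit of $T$ is independent of this quadruple.

Finally, $W,I_1,I_2$ are recovered by inserting $\omega_{I_1}$ and $\omega_{I_2}$ into the limit of $T$. The remaining generators of $\mathcal G$ are conditionally independent of $(\mathbf m_1,\mathbf m_2)$ given $W,I_1,I_2$. ∎

Every nonempty $I_i$ is disjoint from some nonempty $I_j$. So $\mathbf m_i$ has conditional law $\kappa(\omega_{I_i},\cdot)$ whenever $I_i\neq\emptyset$.

### 4.2. Proof of Proposition 4.1

**Step 1: weakness can be read from one subtree.** Say that $I$ *isolates* $z$ if $\eta^{-1}(z)\subset I$ and $s_*\notin\overline I$. Suppose $I=I_i$ isolates $z$. For large $n$, all faces near $z$ are then internal to $\tau_{i,n}$. We claim that $z$ is $(\mathsf c,\theta)$-weak if and only if the following holds.

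> **(W)** There are $\varepsilon>0$ and $b<1$ such that, for all small rational $s$, some triple satisfies $\mathbf m_i(\mathsf c,J_-,J_+,J)<b$, where $J$ contains the $\eta_I$-preimage of $\overline S(z,s,\theta)$ and $J_\pm$ contain the preimages of its closed $\varepsilon$-ends.

The closed square of half-side $s$ and its closed $\varepsilon/4$-ends lie in the open square of half-side $s'$ and its $\varepsilon$-ends, whenever $s<s'\le(1+\varepsilon/2)s$. We can fit rational time sets between the corresponding preimages. Since $v_n\to\eta$ uniformly, the resulting entry of $\mathbf m(\tau_{i,n})$ eventually lies between the two moduli.

Thus weakness implies (W). The same comparison shows that (W) implies weakness, even with $\limsup_n$ in place of $\liminf_n$. By (5), an isolated point therefore cannot be both $(\mathsf c,\theta)$-weak and $(\bar{\mathsf c},\theta+\pi/2)$-weak.

**Step 2: typical points are isolated.** Fix $z\in\mathbb C\setminus\{0,1\}$ with $\mathbb P(z\in\{x_*,\eta(0)\})=0$. This excludes only countably many points.

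By (Q4), $z\notin\mathrm{Geo}$, since a geodesic passing through $z$ would visit $w$ twice. Also by (Q4), all geodesics from $z$ to $x_*$ pass through common points of $\mathrm{Geo}$ arbitrarily close to $z$. From such a point the geodesic to $x_*$ is unique, so $z\notin\mathrm{Cut}$.

Hence $z$ has a single preimage $t_z$, which is a leaf. The intervals $I(t_z,y)$ shrink to $t_z$ as $y\uparrow\mathbf e(t_z)$. So arbitrarily short intervals $I_i$ isolate $z$.

Condition (W) is a Borel condition on $(z,\eta_I,\mathbf m_i)$. By Lemma 4.2,
$$p_\theta(z):=\mathbb P(z\text{ is }(\mathsf c,\theta)\text{-weak}\mid\mathcal G)=\Phi_\theta(z,\omega_I,\eta_I)\tag{7}$$
for every sampled interval $I$ isolating $z$. Here $\Phi_\theta$ is a fixed Borel function. It does not depend on $\mathsf c$, and it is equivariant under isometries fixing $z$.

The samples are i.i.d. given $(W,h,\eta)$, and all isolating samples give the same value in (7). So (7) holds with $I=I(t_z,y)$ for almost every $y$ just below $\mathbf e(t_z)$. In particular, $p_\theta(z)$ is a function of $(W,\eta)$.

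**Step 3: $p_\theta(z)=p_{\theta+\pi/2}(z)$ almost surely.** If the orientation in (B3) is clockwise, reflect $(h,\eta)$ in the line through $z$ of direction $\theta$. Then rotate about $z$ by an independent uniform multiple of $\pi/2$. Keep the notation $(h,W,\eta)$ for the result, and let $p$ be the corresponding value of (7). It equals the original $p_\theta(z)$ or $p_{\theta+\pi/2}(z)$ according to an independent fair coin. So it suffices to show that $p$ is almost surely constant.

The new field still satisfies (Q2) near $z$. By germ triviality, it is enough to prove that $p$ is determined by $h|_{U_0}$ for each small disc $U_0$ centred at $z$. Take two copies $(h,W,\eta)$ and $(h',W',\eta')$ that agree on $U_0$ and are conditionally independent given the field there. We show that $p=p'$.

By (Q1), there is a smaller disc $U$ about $z$ such that the two copies have the same measure on $U$, and the same distances and geodesics between points of $\overline U$. We may assume that $\overline U$ avoids $x_*,x_*',\eta(0),\eta'(0)$. Take $V$ and $w$ from (Q4).

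All geodesics from $V$ to $x_*$ or to $x_*'$ pass through $w$. Hence $D(\cdot,x_*)-D'(\cdot,x_*')$ is constant on $V$. Also $w\in\mathrm{Geo}\cap\mathrm{Geo}'$. So in either copy, a point of $V$ lies in the cut locus exactly when it has several geodesics to $w$. Thus
$$\mathrm{Cut}\cap V=\mathrm{Cut}'\cap V .$$

Choose $I=I(t_z,y)$ with $\eta(\overline I)\subset V$, and let $o$ be the image of its endpoints. By (B2), the skeleton of the subtree coded by $I$ maps onto a component of $\mathrm{Cut}\setminus\{o\}$. This component is relatively open and closed, and its closure lies in $V$. It is therefore also a component of $\mathrm{Cut}'\setminus\{o\}$. Its closure avoids $\eta'(0)$, so it is the skeleton of the subtree coded by an excursion interval $I'$ of $\mathbf e'$.

The resulting identification of the two skeletons preserves label increments. By (B3), it preserves tree lengths, and it preserves the order of branches because both copies are counterclockwise. It also preserves masses, since by (B2) the mass of a subtree is the $\mu$-measure of its image.

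The first and last visit times of a skeleton point are determined by the masses to its left and above it. Hence $\omega_I=\omega'_{I'}$ and $\eta_I=\eta'_{I'}$. The same then holds for all smaller excursion intervals around $t_z$, with levels shifted by a constant. By (7), $p=p'$.

**Step 4: conclusion.** Steps 1–3 give $2p_\theta(z)=p_\theta(z)+p_{\theta+\pi/2}(z)\le1$. Put
$$\xi(z)=1\{z\text{ is }(\mathsf c,\theta)\text{-weak}\}-p_\theta(z).$$
Two distinct typical points are isolated by disjoint sampled intervals. By Lemma 4.2, $\mathbb E[\xi(z)\xi(z')]=0$ for almost every pair $(z,z')$. Hence $\int_B\xi=0$ almost surely for every rational disc $B$, and so $\xi=0$ almost everywhere. An indicator bounded by $1/2$ vanishes. ∎

## 5. The limiting energy

Work in a normalized extraction, on the almost sure event where Proposition 3.4 holds and Proposition 4.1 holds for all $\theta\in\pi\mathbb Q$. The next two results are deterministic on this event and apply along any further subsequence.

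**Lemma 5.1.** *Let $u_n$ be functions on the $\mathsf c$-vertices in an open set $\Omega$. Let $\nu_n$ put mass $|du_n(e)|^2$ at a point of each edge $e\subset\Omega$. Assume $\sup_n\lambda_n\nu_n(\Omega)<\infty$.*

*(a) If the $u_n$ are harmonic, then along a subsequence they are asymptotically equicontinuous at each point of $\Omega$.*

*(b) If $u_n\to u$ locally uniformly, with $u$ continuous, and $\nu_n\to\nu$ vaguely, then $u\in W^{1,2}_{\rm loc}(\Omega)$ and $|\nabla u|^2dx\le\nu$.*

*Proof.* Pass to a subsequence along which $\lambda_n\nu_n$ converges vaguely. Let $\bar\nu$ be the limit plus spherical area measure.

(a) Take $U$ and $V$ from Proposition 3.4(a). By (2) and the maximum principle,
$$\limsup_n\,(\mathrm{osc}_Vu_n)^2\le\bar\nu(\overline U\setminus\{z\}).$$
The right side tends to zero as $U$ shrinks to $z$.

(b) Points are removable for continuous functions of finite energy. So we may assume that $\Omega$ avoids $0,1,\infty$.

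*Sobolev regularity.* For each $z$, $\bar\nu(B(z,2^{-k}))$ is at least a constant times $4^{-k}$. By telescoping, the set of $k$ with
$$\bar\nu(B(z,2^{-k+m+1}))>K\bar\nu(B(z,2^{-k-m-2}))$$
has upper density at most $(2m+3)\log4/\log K$. Fix $K$ so that this is less than $\alpha$.

By Proposition 3.4(b) and (2), each $z$ is the centre of arbitrarily small discs $B$ with the following property. For large $n$, some $\mathsf c$-cycle in $2^{2m+2}B$ surrounds $4B$, and the variation of $u_n$ along it is at most $a(B):=(2K\bar\nu(B))^{1/2}$.

Fix a closed disc $B_0\subset\Omega$ and a small $\delta>0$. By compactness and Vitali's lemma, there are finitely many disjoint such discs $B_i$, with radii $s_i<\delta$, whose triples cover $B_0$. Put
$$g=\sum_ia(B_i)s_i^{-1}1_{4B_i}.$$
Bojarski's inequality [Bo] states that $\|\sum b_i1_{4B_i}\|_2\le C\|\sum b_i1_{B_i}\|_2$ for $b_i\ge0$. Hence $\|g\|_2^2\le CK\bar\nu(\Omega)$.

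Let $x,y\in B_0$ with $|x-y|>8\delta$. Apply Lemma 2.1 to the segment $[x,y]$ and the cycles for which $3B_i$ meets it. Letting $n\to\infty$ gives
$$|u(x)-u(y)|\le\sum_{3B_i\cap[x,y]\ne\emptyset}a(B_i)+o_\delta(1)\le\int_{[x,y]}g+o_\delta(1),$$
where the error comes from the modulus of continuity of $u$. Take $y=x+t$, integrate in $x$, and let $\delta\to0$. This gives $\|u(\cdot+t)-u\|_{L^2(B_0\cap(B_0-t))}\le C'|t|$. Thus $u\in W^{1,2}_{\rm loc}$.

*The sharp constant.* Almost every $z$ has three properties: it is an $L^2$ Lebesgue point of $\nabla u$, the measure $\nu$ has a finite density $\nu'(z)$ there, and it is not $(\mathsf c,\theta)$-weak for any $\theta\in\pi\mathbb Q$. Fix such $z$ and $\theta$, and a small $\varepsilon>0$. There are $s_j\to0$ with
$$\liminf_n\mathrm{Mod}_n^{\mathsf c}(z,s_j,\theta,\varepsilon)\ge1-\varepsilon .$$

Modulo constants, the functions $s_j^{-1}u(z+s_je^{i\theta}\cdot)$ converge in $W^{1,2}((-1,1)^2)$ to $(x,y)\mapsto ax+by$. Here $a$ and $b$ are the derivatives of $u$ at $z$ in directions $\theta$ and $\theta+\pi/2$. Along a subsequence the convergence is uniform on almost every vertical segment. Choose two such segments $x=\pm t$, with $1-2\varepsilon<t<1-\varepsilon$.

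Every path joining the two ends crosses both segments. So, as $n\to\infty$, its $|du_n|$-length is at least $2s_j(t|a|-|b|-o_j(1))$. By the definition of modulus,
$$\nu(\overline S(z,s_j,\theta))\ge(1-\varepsilon)\,4s_j^2\,\big(t|a|-|b|-o_j(1)\big)_+^2 .$$
Let $j\to\infty$, then $\varepsilon\to0$, and then let $\theta$ tend to the direction of $\nabla u(z)$. We get $\nu'(z)\ge|\nabla u(z)|^2$. ∎

For an annulus $A$ bounded by two smooth curves, let $\mathrm{Cap}(A)$ be its conformal capacity. Let $\mathrm{Cap}^{\mathsf c}_n(A)$ be the least energy of a function on $M_n^{\mathsf c}$ equal to $0$ on one side of $A$ and $1$ on the other.

**Proposition 5.2.** *For every such annulus,*
$$\limsup_n\frac{\mathrm{Cap}_n^{\mathsf c}(A)}{\lambda_n}\le\frac{\mathrm{Cap}(A)}{\lambda_\infty}.$$

*Proof.* Write $c_n=\mathrm{Cap}^{\mathsf c}_n(A)$, and suppose that $c_n/\lambda_n\to b\in(0,\infty]$ along a subsequence.

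Take the harmonic conjugate of the minimizer and divide it by $c_n$. This is a multivalued harmonic function on the dual vertices in $A$, with period one and energy at most $1/c_n$. Since $\lambda_n/c_n$ is bounded, Lemma 5.1 applies to its local branches.

Along a further subsequence, and modulo constants, these functions converge to a multivalued $v\in W^{1,2}_{\rm loc}(A)$ of period one, with $\int_A|\nabla v|^2\le\liminf1/c_n$. Mapping $A$ to a round annulus and applying Cauchy–Schwarz on circles gives $\int_A|\nabla v|^2\ge1/\mathrm{Cap}(A)$. Hence $\limsup c_n\le\mathrm{Cap}(A)$ along this subsequence, and $b\le\mathrm{Cap}(A)/\lambda_\infty$. ∎

### Proof of Theorem 2(i)

Since $\varepsilon_0$ may be arbitrarily small, it suffices to show that $\Lambda$ is bounded. Suppose not. Then there is a sequence $r\to\infty$ along which $\Lambda(r)=\max_{3\le r'\le r}\Lambda(r')\to\infty$.

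By (H2) and (H3), choose an integer $k$ such that, for all $r$,
$$\mathbb P\big(|B_{2r}^\bullet|\ge kr^4/2\ \text{ or }\ H_{2r}>\sqrt k\,r^2\big)\le\varepsilon_0/2 .$$
Take an extraction from the sizes $n=kr^4$. Then $\lambda_n=\Lambda(r)$ is a normalization with $\lambda_\infty=\infty$.

Let $E_n$ be the event that the hull of radius $2r$ at the root of $Q_n$ exists and $\mathrm{EL}(\mathcal A_r)\ge\lambda_n$. By the definition of $\Lambda$ and the reverse of (3), $\mathbb P(E_n)\ge\varepsilon_0/(2C)$. So with positive probability infinitely many $E_n$ occur.

On that event, pass to a subsequence along which the two closed sides of $\mathcal A_r$ converge in the Hausdorff sense. The limits are continua at $D$-distance at least $k^{-1/4}$. Choose a smooth annulus $A$ that separates them and whose closure avoids both.

Let $w$ be the minimizer for $\mathrm{Cap}_n^{\bar{\mathsf c}}(A)$. For large $n$ and each $t\in(0,1)$, the duals of the edges between $\{w\le t\}$ and $\{w>t\}$ contain a separating $\mathsf c$-cycle in $\mathcal A_r$. Integrating in $t$ shows that every admissible $\rho$ satisfies $1\le\|\rho\|_2\mathcal E(w)^{1/2}$. By Proposition 5.2,
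$$\mathrm{EL}^{\mathsf c}(\mathcal A_r)\le\mathrm{Cap}_n^{\bar{\mathsf c}}(A)=o(\lambda_n)$$
for both colours. This contradicts $E_n$. ∎

From now on we use the constant normalization $\lambda_n=\bar\Lambda:=\max(1,\sup\Lambda)$, which is valid in every extraction.

**Corollary 5.3.** *Almost surely in every extraction, the following hold.*

*(a) If $u_n\to u\in C(\hat{\mathbb C})$ uniformly and $\sup_n\mathcal E(u_n)<\infty$, then $u\in W^{1,2}$ and $\int|\nabla u|^2\le\liminf\mathcal E(u_n)$.*

*(b) Every smooth $\varphi$ is a uniform limit of functions $\varphi_n$ on $M_n$ with $\limsup\mathcal E(\varphi_n)\le\int|\nabla\varphi|^2$.*

*Proof.* Part (a) is Lemma 5.1(b).

For (b), use Sard's theorem to choose finitely many disjoint intervals $[a_i,b_i]$ of regular values of $\varphi$. Take each of length less than $\varepsilon$, together covering all but length $\varepsilon$ of the range. Each set $\{a_i<\varphi<b_i\}$ is a finite union of smooth annuli.

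Let $w_{i,n}$ minimize the energy among functions equal to $0$ on $\{\varphi\le a_i\}$ and $1$ on $\{\varphi\ge b_i\}$. By Proposition 5.2,
$$\limsup_n\,(b_i-a_i)^2\mathcal E(w_{i,n})\le\int_{\{a_i<\varphi<b_i\}}|\nabla\varphi|^2 .$$
For large $n$, different $w_{i,n}$ vary on disjoint sets of edges. So $\min\varphi+\sum_i(b_i-a_i)w_{i,n}$ has the required energy bound, and it is within $2\varepsilon$ of $\varphi$. Let $\varepsilon\to0$ slowly. ∎

## 6. The isocapacitary inequality

We prove Theorem 2(ii). Let $v=\min(\pi_n(A),\pi_n(B))$. The letter $K$ denotes tight random constants that do not depend on $A$ or $B$.

If $v\le n^{-0.3}$, then $R_n(A,B)\le\mathrm{diam}(M_n)\le Kn^{1/4}\le Kv^{-5/6}$.

Suppose now that $v>n^{-0.3}$. We may assume that $N_0(n)$ exceeds a large constant. We may also assume $L^{-N_0(n)}\ge n^{-0.001}$, since this holds with probability tending to one. Let $N\ge N_0(n)$ be the least integer with $\delta:=L^{-N}\le v^{4/5}$. Then
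$$\delta\ge L^{-N_0(n)}v^{4/5}\ge n^{-0.241},$$
so Lemma 3.2 applies. Measure distances in $Q_n$ in units of $n^{1/4}$.

Let $\gamma$ be a shortest path in $Q_n$ between the sets $A$ and $B$. Place points $x_1,\dots,x_k$ along it at spacing about $\delta^{1.01}/10$, so that $k\le K\delta^{-1.01}$. For each $i$, Lemma 3.2 gives a good annulus $\mathcal A^i$, centred within $\delta^{1.02}$ of $x_i$, with inner radius in $[\delta^{1.01}/2,\delta]$. It satisfies $\mathrm{EL}(\mathcal A^i)\le\bar\Lambda$. The insides of the inner boundaries cover $\gamma$.

Let $O_i$ be the inside of the outer boundary. By Lemma 3.2(b) and (H1), $\pi_n(O_i)<\delta^{5/4}\le v$. So $O_i$ contains neither $A$ nor $B$. No two of the $O_i$ cover the sphere.

We claim that $O_i\cap O_j=\emptyset$ whenever $d(x_i,x_j)>7\delta$. The boundary of $O_i$ lies within $3\delta$ of $x_i$, so the two boundaries are disjoint. If the claim fails, the domains are nested, say $O_j\subset O_i$. By symmetry, assume $x_j$ lies between $A$ and $x_i$ on $\gamma$.

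Consider the connected set formed by $A$, its edges, and the part of $\gamma$ from $A$ to $x_j$. Since $\gamma$ is shortest, this set stays at distance more than $6\delta$ from $x_i$, so it avoids $\partial O_i$. It contains $x_j\in O_i$. Hence $A\subset O_i$, a contradiction.

Each edge therefore lies in at most $C\delta^{-0.01}$ of the annuli. Let $u=0$ on $A$ and $u=1$ on $B$, and choose a cycle satisfying (2) in each annulus. By Lemma 2.1 these cycles connect $A$ to $B$. Thus
$$1\le\sum_{i\le k}\big(\bar\Lambda\,\mathcal E(u;\mathcal A^i)\big)^{1/2}\le\big(C\bar\Lambda\,k\,\delta^{-0.01}\mathcal E(u)\big)^{1/2}.$$
It follows that $R_n(A,B)\le K\delta^{-1.02}\le Kv^{-0.816}\le Kv^{-5/6}$. ∎

## 7. The walk

### 7.1. Green bounds and mixing

Let $\Delta_n$ be the graph Laplacian with unit conductances. Let $G_nf$ solve $-\Delta_nu=(f-\pi_nf)\pi_n$ with $\pi_nu=0$. Then
$$n(P_n-I)G_nf=-\tfrac12(f-\pi_nf).\tag{8}$$
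Norms below are taken with respect to $\pi_n$.

Let $g_{xy}$ solve $-\Delta_ng=\delta_x-\delta_y$ and have $\pi_n$-median zero. Its superlevel and sublevel sets are connected, by the maximum principle. The function $\min(g_{xy}^+,t)/t$ has energy at most $1/t$. Hence, when $\{g_{xy}\ge t\}$ is nonempty,
$$R_n(\{g_{xy}\ge t\},\{g_{xy}\le0\})\ge t.\tag{9}$$
Theorem 2(ii), applied also to $-g_{xy}$, gives $\pi_n(|g_{xy}|\ge t)\le2(K_n/t)^{6/5}$. So $\|g_{xy}\|_{7/6}\le CK_n$. Summation by parts gives
$$G_nf(x)-G_nf(y)=\pi_n\big(g_{xy}\,(f-\pi_nf)\big),\tag{10}$$
and therefore
$$\|G_nf\|_\infty\le CK_n\|f\|_7.\tag{11}$$

*Proof of Theorem 2(iii).* By symmetry of $G_n$ and interpolation, (11) implies $\|G_n\|_{7/4\to7/3}\le CK_n$. By duality this is the Sobolev inequality
$$\|u-\pi_nu\|_{7/3}^2\le CK_n\,\mathcal E(u).\tag{12}$$

The same inequality, with a tight constant, holds on the dual map. It then holds on $Q_n$, for three reasons:

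- The stationary law of $Q_n$ is the average of those of the two diagonal maps.
- Each diagonal energy is at most $2\mathcal E_{Q_n}(u)$.
- The means of $u$ on the two colours differ by at most $(\mathcal E_{Q_n}(u)/2n)^{1/2}$.

By (12) and Hölder's inequality, a function supported on a set of mass $v\le1/2$ satisfies $\|u\|_2^2\le CK_nv^{1/7}\mathcal E(u)$. So the spectral profile $\Sigma$ of the lazy walk satisfies $\Sigma(v)\ge v^{-1/7}/(CK_nn)$ for $v\le8$, using the spectral gap when $v>1/2$.

The uniform mixing time is at most $C+C\int_0^8dv/(v\Sigma(v))$ [GMT], which is $O(K_nn)$. The lower bound for $M_n$ follows from the relaxation-time bound and Theorem 1(ii), proved below. ∎

### 7.2. The Poisson equation

We now also require the tight variables $K_n$ to converge in our extractions.

**Proposition 7.1.** *Almost surely in every extraction, the following hold. If $\sup_n\|f_n\|_\infty<\infty$, then every subsequence of $G_nf_n$ has a further subsequence converging uniformly to a continuous function. If $f_n\to f\in C(\hat{\mathbb C})$ uniformly, then $G_nf_n\to Gf$ uniformly.*

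*Proof.* We may assume $\pi_nf_n=0$. By (11), $u_n=G_nf_n$ is bounded, and so is its energy $\pi_n(f_nu_n)$.

For a small disc $U$, write $f_n=f_n'+f_n''$, where $f_n'$ equals $f_n$ on $U$, is constant outside $U$, and has mean zero. By (11),
$$\limsup_n\|G_nf'_n\|_\infty\le C'\mu(\overline U)^{1/7}.$$
The functions $G_nf''_n$ are harmonic in $U$ and have bounded energy. Apply Lemma 5.1(a) for all $U$ in a countable basis. Along a diagonal subsequence the $u_n$ are asymptotically equicontinuous, which gives the first assertion.

Now suppose $f_n\to f$, and let $u$ be a subsequential limit. The function $u_n$ minimizes $w\mapsto\frac12\mathcal E(w)-\pi_n(f_nw)$. By Corollary 5.3, for every smooth $\varphi$,
$$\tfrac12\int|\nabla u|^2-\int fu\,d\mu\le\tfrac12\int|\nabla\varphi|^2-\int f\varphi\,d\mu .$$
By mollification this extends to all continuous $\varphi\in W^{1,2}$. Hence $-\Delta u=f\mu$. Also $\mu u=0$, so $u=Gf$. ∎

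### 7.3. Proof of Theorem 1

We first prove (i)–(iii) almost surely in an extraction. Let $\phi_n(x)$ be the value of $\eta$ at the first contour time of $x$, and send the marked vertex to $x_*$. This differs from the drawing of Lemma 2.2 by $o(1)$, uniformly. Statement (1) holds by (B1).

**(i)** Combine (8), Proposition 7.1 and (Q5). Every $u$ in the domain of the limiting generator is a uniform limit of functions $u_n$ such that $n(P_n-I)u_n$ converges uniformly to the generator applied to $u$.

By the approximation theorem for Feller processes [EK, Theorems 1.6.5 and 4.2.12], this implies $\mathbf P_{x_n}^n\to\mathbf P_z$ whenever $\phi_n(x_n)\to z$. The sphere is compact and $z\mapsto\mathbf P_z$ is continuous, so the convergence is uniform in the starting point.

**(ii)** Let $\varphi_1,\dots,\varphi_k$ be the first nonconstant eigenfunctions of the limit. Apply the min–max principle to the span of $1,G_n\varphi_1,\dots,G_n\varphi_k$. Since $\mathcal E(G_n\varphi_i,G_n\varphi_j)=\pi_n(\varphi_iG_n\varphi_j)$, Proposition 7.1 gives $\limsup n\ell_k^n\le\ell_k$.

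Conversely, let $\varphi$ be an $L^2$-normalized discrete eigenfunction with index $1\le j\le k$. Then $\varphi=2n\ell_j^nG_n\varphi$. By (11),
$$\|\varphi\|_\infty\le CK_n\,n\ell^n_j\,\|\varphi\|_\infty^{5/7},$$
so these eigenfunctions are uniformly bounded. By Proposition 7.1, along subsequences they converge uniformly to orthonormal eigenfunctions of the limit. Hence $\liminf n\ell_k^n\ge\ell_k$.

**(iii)** Suppose $\phi_n(x_1)\to z_1$ and $\phi_n(x_2)\to z_2\neq z_1$, where the vertices depend on $n$. Put $g_n=g_{x_1x_2}$.

Connected subgraphs of spherical diameter at least $\varepsilon$ are at bounded resistance from one another. To see this, cover the sphere by finitely many discs $V$ from Proposition 3.4(a), with $\mathrm{diam}\,U<\varepsilon$, and apply (2) and Lemma 2.1.

The sets $\{g_n\le0\}$ and $\{g_n\ge0\}$ have mass at least $1/2$, so their diameters are bounded below. Every nonempty superlevel set contains $x_1$, and every nonempty sublevel set contains $x_2$. By (9), $g_n$ is therefore locally bounded away from $z_1$ and $z_2$.

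The truncation of $g_n$ to $[-t,t]$ has energy at most $2t$. So by Lemma 5.1(a), a subsequence converges locally uniformly away from $z_1,z_2$ to a continuous function $g$. The $L^{7/6}$ bound lets us pass to the limit in (10):
$$\int g\,(f-\mu f)\,d\mu=Gf(z_1)-Gf(z_2)\qquad\text{for all }f\in C(\hat{\mathbb C}).$$
Since $\mu$ has full support,
$$g(z)=\frac1{2\pi}\log\frac{|z-z_2|}{|z-z_1|}+\text{const}.$$
Part (iii) follows from compactness and the identity
$$2\big(g_n(x_3)-g_n(x_4)\big)=R_n(x_1,x_4)+R_n(x_2,x_3)-R_n(x_1,x_3)-R_n(x_2,x_4).$$

**The full sequence.** Combine the countably many errors in the theorem into one $[0,1]$-valued error, using truncation and summable weights. Let $\epsilon_n$ be the infimum of its expectation over all couplings of $M_n$ with $h$ and all choices of $\phi_n$.

Every subsequence contains an extraction, along which $\epsilon_n\to0$. Hence $\epsilon_n\to0$ along the full sequence. Take nearly optimal couplings and make them conditionally independent given $h$. ∎

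## References

- [AHS] J. Aru, Y. Huang, X. Sun, Two perspectives of the 2D unit area quantum sphere and their equivalence, *Comm. Math. Phys.* 356 (2017).
- [AJKM] O. Angel, E. Jacob, B. Kolesnik, G. Miermont, The snake in the Brownian sphere, arXiv:2502.13074.
- [BC] Z. Balogh, M. Csörnyei, Scaled-oscillation and regularity, *Proc. AMS* 134 (2006).
- [Be] N. Berestycki, Diffusion in planar Liouville quantum gravity, *Ann. IHP Probab. Stat.* 51 (2015).
- [BeC] I. Benjamini, N. Curien, Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points, *GAFA* 23 (2013).
- [BG] N. Berestycki, E. Gwynne, Random walks on mated-CRT planar maps and Liouville Brownian motion, *Comm. Math. Phys.* 395 (2022).
- [Bo] B. Bojarski, Remarks on Sobolev imbedding inequalities, *Lecture Notes in Math.* 1351 (1988).
- [BoG] J. Bouttier, E. Guitter, Distance statistics in quadrangulations with a boundary, or with a self-avoiding loop, *J. Phys. A* 42 (2009).
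- [CDP] W.-K. Chen, N. Dafnis, G. Paouris, Improved Hölder and reverse Hölder inequalities for Gaussian random vectors, *Adv. Math.* 280 (2015).
- [DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, Weak LQG metrics and Liouville first passage percolation, *PTRF* 178 (2020).
- [DKRV] F. David, A. Kupiainen, R. Rhodes, V. Vargas, Liouville quantum gravity on the Riemann sphere, *Comm. Math. Phys.* 342 (2016).
- [DMS] B. Duplantier, J. Miller, S. Sheffield, Liouville quantum gravity as a mating of trees, *Astérisque* 427 (2021).
- [Dy] A. Dykhne, Conductivity of a two-dimensional two-phase system, *Sov. Phys. JETP* 32 (1971).
- [EK] S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.
- [FM] I. Fonseca, S. Müller, Quasi-convex integrands and lower semicontinuity in $L^1$, *SIAM J. Math. Anal.* 23 (1992).
- [GH] E. Gwynne, T. Hutchcroft, Anomalous diffusion of random walk on random planar maps, *PTRF* 178 (2020).
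- [GM1] E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$, *Invent. Math.* 223 (2021).
- [GM2] E. Gwynne, J. Miller, Random walk on random planar maps: spectral dimension, resistance and displacement, *Ann. Probab.* 49 (2021).
- [GMS] E. Gwynne, J. Miller, S. Sheffield, The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity, *Ann. Probab.* 49 (2021); and the Poisson–Voronoi version, *Comm. Math. Phys.* 374 (2020).
- [GMT] S. Goel, R. Montenegro, P. Tetali, Mixing time bounds via the spectral profile, *Electron. J. Probab.* 11 (2006).
- [GN] O. Gurel-Gurevich, A. Nachmias, Recurrence of planar graph limits, *Ann. of Math.* 177 (2013).
- [GPS] E. Gwynne, J. Pfeffer, S. Sheffield, Geodesics and metric ball boundaries in Liouville quantum gravity, arXiv:2010.07889.
- [GRV] C. Garban, R. Rhodes, V. Vargas, Liouville Brownian motion, *Ann. Probab.* 44 (2016).
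- [HK] J. Heinonen, P. Koskela, Definitions of quasiconformality, *Invent. Math.* 120 (1995).
- [Ho] N. Holden, The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity, arXiv:2610.10501.
- [HS] N. Holden, X. Sun, Convergence of uniform triangulations under the Cardy embedding, *Acta Math.* 230 (2023).
- [Kr] M. Krikun, Local structure of random quadrangulations, arXiv:math/0512304.
- [Le1] T. Lehéricy, First-passage percolation in random planar maps and Tutte's bijection, arXiv:1906.10079.
- [Le2] T. Lehéricy, Uniform mixing time and bottlenecks in uniform finite quadrangulations, arXiv:2105.04975.
- [LG1] J.-F. Le Gall, Geodesics in large planar maps and in the Brownian map, *Acta Math.* 205 (2010).
- [LG2] J.-F. Le Gall, Uniqueness and universality of the Brownian map, *Ann. Probab.* 41 (2013).
- [LGL] J.-F. Le Gall, T. Lehéricy, Separating cycles and isoperimetric inequalities in the uniform infinite planar quadrangulation, *Ann. Probab.* 47 (2019).
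- [LGM] J.-F. Le Gall, G. Miermont, Scaling limits of random trees and planar maps, *Clay Math. Proc.* 15 (2012).
- [Mi1] G. Miermont, On the sphericity of scaling limits of random planar quadrangulations, *Electron. Commun. Probab.* 13 (2008).
- [Mi2] G. Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations, *Acta Math.* 210 (2013).
- [MS] J. Miller, S. Sheffield, Liouville quantum gravity and the Brownian map I–III, *Invent. Math.* 219 (2020), *Ann. Probab.* 49 (2021), *PTRF* 179 (2021).
- [O1] OpenAI, Canonical conformal limits of subcritical FK planar maps, preprint (2026), github.com/openai/math.
- [O2] OpenAI, Spectral convergence for critical FK–Ising planar maps; and Random walks on critical FK–Ising maps and Liouville Brownian motion, preprints (2026), same repository.
- [O3] OpenAI, A linear clock for random walk on tree-weighted planar maps, preprint (2026), same repository.
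- [Ri] A. Riera, Isoperimetric inequalities in the Brownian plane, arXiv:2103.14573.
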